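\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Tbb}{\mathbb T}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Gc}{\mathcal G}
\newcommand{\yb}{\mathbf y}
\newcommand{\nb}{\mathbf n}

\title{Multidimensional Spectral Factorization with a Number of\\ Noise Inputs Linear in the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of constructing a shaping filter for a stationary random field on $\Zbb^d$ with a positive rational spectral density. This is the last step of every identification procedure based on covariance and cepstral extension. For $d\geq2$ one white noise input is in general not enough. The known factorizations use a number of inputs which depends on the density or, if denominators are allowed, grows exponentially with $d$. We show that linearly many inputs suffice. Every positive rational density is generated by a stable rational filter with $d$ inputs. Every positive trigonometric polynomial in $d$ variables, whatever its degree and its minimum, is a sum of at most $4d$ squared moduli of polynomials, and is therefore generated by a causal finite impulse response filter with $4d$ inputs. The latter bound is optimal up to the factor four, because a nearest-neighbor field requires $d$ inputs. The proof eliminates one variable at the price of one input, and then removes the denominators at no further cost once the number of inputs is about $4d$.
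\end{abstract}

\noindent\textbf{Key words.} Multidimensional spectral factorization, Fej\'er--Riesz theorem, shaping filter, rational covariance extension, sums of squares.

\smallskip
\noindent\textbf{AMS subject classifications.} 42A05, 47A68, 11E25, 60G60, 93E12

\section{Introduction}\label{sec:intro}

A stationary random field is commonly modeled as the output of a linear time-invariant system, the shaping filter, whose input is white noise. Models of this kind are used in image processing and in radar, where the index of the field has three or more components. When the filter is identified from a finite number of moments, two steps are needed. One first finds a rational spectral density matching the moments, and then recovers the filter from the density by spectral factorization.

In the unidimensional case both steps are well understood. Rational densities matching a set of covariances are obtained by convex optimization \cite{Georgiou,BGL}, and cepstral data can be added to the problem \cite{BEL,Enqvist}. The Fej\'er--Riesz theorem then writes the numerator and the denominator as squared moduli of polynomials.

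In the multidimensional case the first step has been developed in \cite{RKL,ZFKZ}. Zhu and Zorzi \cite{ZZ} obtained, for every dimension $d$, a well-posed estimator which is a positive rational function, matches the covariances, and approximates generalized cepstral coefficients. The second step has remained an obstacle, as is pointed out in \cite{ZFKZ,ZZ,ZZ2}. A positive trigonometric polynomial in several variables is rarely a single squared modulus; see \cite{GW} for the conditions on a stable factor when $d=2$. It is always a finite sum of squared moduli \cite{Schmudgen,Dritschel04}, each of which corresponds to one noise input, but the number of terms furnished by these theorems depends on the polynomial. For $d=2$ one may allow zeros \cite{Scheiderer06}; see \cite{Dritschel,DKMV} for matrix coefficients and for bounds in terms of the degree. The number of terms also controls the number of generators of tight wavelet frames \cite{CPSS}. For rational factors, Pfister's theorem \cite{Pfister} gives $2^d$ real squares, that is, $2^{d-1}$ complex inputs, without any guarantee of stability. This has been lowered by one real square in low degree \cite{Benoist}, and Mah\'e \cite{Mahe} obtained bounds, again exponential, for denominators without real zeros. We know of no published bound independent of the polynomial for polynomial factors with $d\geq2$, and of no subexponential bound for rational ones.

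In this paper we prove that the number of inputs is linear in the dimension. Stable rational filters need at most $d$ inputs. For polynomial factors the worst case lies between $d$ and $4d$. In the three-dimensional case, for instance, three inputs suffice for a stable filter and eight for a finite impulse response (FIR) filter.

The proof adapts several classical ideas. The identity of Lemma~\ref{lem:norm} is an explicit form of the norm principles of Scharlau and Knebusch \cite[Chap.~VII]{Lam}. We evaluate it at a point which separates the minimum-phase factor from all other factors, and this is what produces the sign we need. The subsequent degree reduction is in the spirit of Cassels \cite{Cassels}. Denominators are removed by a strong approximation argument of the type used by Eichler and Kneser \cite{Kneser}, combined with Pfister's doubling of matrices and with the stable range technique of \cite{Bass,MKV}. The use of the Borsuk--Ulam theorem for lower bounds goes back to \cite{DLP}.

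The paper is organized as follows. Section~\ref{sec:classic} recalls the classic factorization problem, and Section~\ref{sec:generalized} introduces the version with several inputs and states the main theorem. Section~\ref{sec:elim} shows how to eliminate one variable. Section~\ref{sec:denom} removes the denominators, and Section~\ref{sec:lower} proves the lower b ound. Section~\ref{sec:filters} applies the results to spectral estimators, and Section~\ref{sec:concl} concludes.

\emph{Notation.} We write $\Tbb^k$ for the torus $|z_1|=\dots=|z_k|=1$, with $z_j=e^{i\theta_j}$. Let $\Ac_k=\Rbb[z_1^{\pm1},\dots,z_k^{\pm1}]$, and let $\Bc_k$ be the ring of \emph{stable} rational functions $a/q$, where $a,q\in\Ac_k$ and $q$ has no zero on $\Tbb^k$. We set $\Ac_0=\Bc_0=\Rbb$. The units of $\Bc_k$ are its elements without zeros on $\Tbb^k$. The involution $f^*(z)=f(z^{-1})$ is complex conjugation on the torus; on matrices it includes transposition, and $|x|^2:=x^*x$ for a column vector or a scalar $x$. An element $f$ is \emph{Hermitian} if $f^*=f$, and \emph{positive} if in addition $f>0$ on the whole torus. A vector is \emph{unimodular} over a ring if its entries generate the unit ideal. We shall often use the Weierstrass theorem in the following form: a continuous function on $\Tbb^k$ with $F(\bar z)=\overline{F(z)}$ is a uniform limit of elements of $\Ac_k$, and of Hermitian ones if $F$ is real-valued.

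\section{Classic formulation}\label{sec:classic}

Let $\yb$ be a zero-mean real-valued stationary random field on $\Zbb^d$ with a positive spectral density $\Phi\in\Bc_d$. The estimator of \cite{ZZ} is of this type. Given feasible covariances, generalized cepstral coefficients, a regularization parameter, and an integer $\nu\geq d/2+1$, it returns
\begin{equation}\label{eq:estimator}
\hat\Phi=(\hat P/\hat Q)^\nu,\qquad \hat P,\hat Q\in\Ac_d \text{ positive},
\end{equation}
and $\hat\Phi$ reproduces the covariances exactly. The estimator of \cite{RKL} has the same form with $\nu=1$ whenever its numerator and denominator are positive.

Every $W\in\Bc_d$ has an exponentially decaying impulse response. If $\nb$ is a normalized white noise, then $W\nb$ has spectral density $|W|^2$. The filter is FIR if $W\in\Ac_d$. In that case it becomes causal, in all $d$ directions at once, after multiplication by a monomial, which does not change $|W|^2$.

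\begin{problem}\label{pb:classic}
Given a positive $P\in\Ac_d$, find $b\in\Ac_d$ such that $P=|b|^2$.
\end{problem}

If Problem~\ref{pb:classic} is solved for $\hat P$ and $\hat Q$, with factors $b$ and $a$, then $(b/a)^\nu$ is a shaping filter for \eqref{eq:estimator}. The experiments in \cite{ZZ} use densities built in this way. For $d=1$ a solution always exists. For $d\geq2$ there is none already for the nearest-neighbor density
\begin{equation}\label{eq:nn}
P_\varepsilon=\varepsilon+\sum_{j=1}^d(1-\cos\theta_j),\qquad \varepsilon>0,
\end{equation}
as we shall see in Section~\ref{sec:lower}.

\section{Generalized problem}\label{sec:generalized}

If $\nb_1,\dots,\nb_r$ are uncorrelated normalized white noises and $W\in\Bc_d^r$, then $\sum_jW_j\nb_j$ has spectral density $|W|^2=\sum_j|W_j|^2$. This leads to the following relaxation.

\begin{problem}\label{pb:general}
Find the least number $r(d)$ such that every positive $P\in\Ac_d$ can be written as $P=|b|^2$ with $b\in\Ac_d^{r(d)}$.
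\end{problem}

The degree of $b$ is not restricted, and it is not clear a priori that $r(d)$ is finite. Throughout the paper $M$ denotes the least power of two which is greater than $d$, and $N:=2M$. Hence
\begin{equation}\label{eq:MN}
d+1\leq M\leq 2d,\qquad N\leq 4d.
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\geq1$.
\begin{enumerate}
\item[(i)] Every positive $\Phi\in\Bc_d$ can be written as $\Phi=|W|^2$ with $W\in\Bc_d^d$.
\item[(ii)] Every positive $P\in\Ac_d$ can be written as $P=|b|^2$ with $b\in\Ac_d^N$.
\item[(iii)] The polynomial \eqref{eq:nn} can be written as $|b|^2$ with $b\in\Ac_d^r$ if and only if $r\geq d$.
\end{enumerate}
In particular,
\[
d\leq r(d)\leq 4d.
\]
\end{theorem}

The three statements are proved in Sections~\ref{sec:elim}, \ref{sec:denom}, and \ref{sec:lower}, respectively.

\begin{remark}\label{rem:complex}
We use real coefficients because the field is real-valued. The proofs of (i) and (ii) also hold for complex coefficients: the involution then conjugates the coefficients, and the symmetry condition in the Weierstrass theorem is dropped. Thus a strictly positive real polynomial in $\cos\theta_j,\sin\theta_j$ is a sum of $8d$ squares of such polynomials, and of $2d$ squares of rational functions without poles on the torus. With complex factors the lower bound becomes $d/2$, as one sees by separating the real and imaginary parts of their coefficients.
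\end{remark}

\begin{remark}
Strict positivity is essential in (ii) when $d\geq3$. There are nonnegative trigonometric polynomials which are not sums of squares \cite{Scheiderer00}, and the sums of squares with zeros have unbounded length \cite{CDLR}.
\end{remark}

\section{Elimination of one variable}\label{sec:elim}

Fix $k\geq0$ and let $D:=\Bc_k[w,w^{-1}]\subset\Bc_{k+1}$. For each fixed point of $\Tbb^k$, a positive element of $D$ has a Fej\'er--Riesz factor in $w$, but this factor is not a rational function of the point. The next result shows that rationality costs a single extra term, whose weight does not depend on $w$.

\begin{proposition}\label{prop:step}
For every positive $P\in D$ there exist a positive $s\in\Bc_k$ and $a,b,y\in D$ such that
\begin{equation}\label{eq:step}
P=|a|^2+s|b|^2\qquad\text{and}\qquad |y|^2+s\in PD.
\end{equation}
\end{proposition}

We prepare the proof with a change of variable and two lemmas. Write $P=\sum_{|j|\leq n}P_jw^j$ with $n\geq1$, and let $p:=\sum_jP_j$ be its value at $w=1$, a positive element of $\Bc_k$. Put
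\[
\xi=\frac{1+w}{1-w},\qquad\text{so that}\qquad \xi^*=-\xi,\quad w=\frac{\xi-1}{\xi+1}.
\]
Then
\begin{equation}\label{eq:f}
(1-\xi^2)^nP=(-1)^np\,f(\xi),\qquad f(\xi)=\xi^{2n}+f_1\xi^{2n-1}+\dots+f_{2n},
\end{equation}
with $f_j\in\Bc_k$. We have $f^*=f$, that is, $f_j^*=(-1)^jf_j$. At each point of $\Tbb^k$ the roots of $f$ are therefore symmetric about the imaginary axis, and none of them lies on it because $P>0$.

In the first lemma the roots $\alpha_1,\dots,\alpha_{2n}$ of $f$ are regarded as indeterminates. For each subset $I\subset\{1,\dots,2n\}$ with $n$ elements define
\[
\lambda_I:=\sum_{j\in I}\alpha_j-\sum_{j\notin I}\alpha_j,\qquad\text{and let}\qquad \chi(t):=\prod_{I}(t-\lambda_I).
\]
The involution acts by $\alpha_j\mapsto-\alpha_j$, $\xi\mapsto-\xi$, $t\mapsto t$, in agreement with $f_j^*=(-1)^jf_j$.

\begin{lemma}\label{lem:norm}
We have $\chi=\chi^*\in\Zbb[f_1,\dots,f_{2n}][t]$, and there is $Y\in\Zbb[f_1,\dots,f_{2n}][t,\xi]$ such that
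\[
YY^*\equiv\chi\pmod{f(\xi)}.
\]
\end{lemma}

\begin{proof}
The polynomial $\chi$ is symmetric in the $\alpha_j$, and $\lambda_I^*=-\lambda_I=\lambda_{I^c}$. This gives the first claim. The product $\prod_{I\ni1}(t-\lambda_I)$ is symmetric in $\alpha_2,\dots,\alpha_{2n}$. Hence it is a polynomial in $t$, $\alpha_1$, and the coefficients of $f(\xi)/(\xi-\alpha_1)$, and the latter are polynomials in $\alpha_1,f_1,\dots,f_{2n}$. So the product equals $Y(t,\alpha_1)$ for some $Y$ of the stated form. Permuting the roots and applying the involution, we obtain for every $j$
\[
Y(t,\alpha_j)=\prod_{I\ni j}(t-\lambda_I),\qquad Y^*(t,\alpha_j)=\prod_{I\not\ni j}(t-\lambda_I).
\]
Thus $YY^*-\chi$ vanishes at $\xi=\alpha_1,\dots,\alpha_{2n}$, and its remainder modulo $f$ is zero.
\end{proof}

Lemma~\ref{lem:norm} is a polynomial identity in the coefficients. It therefore holds for the $f_j\in\Bc_k$ in \eqref{eq:f}, whether or not the roots are distinct. Next we choose $t$ so as to obtain a negative value.

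\begin{lemma}\label{lem:sign}
There exist a positive $s\in\Bc_k$, a polynomial $y_0\in\Bc_k[\xi]$, and $a_n,b_n\in\Bc_k$ such that
\[
y_0y_0^*+s\equiv0\pmod f,\qquad p=|a_n|^2+s|b_n|^2.
\]
\end{lemma}

\begin{proof}
By continuity of the roots and compactness, there is $\gamma>0$ with $|\operatorname{Re}\alpha_j|\geq\gamma$ for all $j$ and all points of $\Tbb^k$. Fix a point, and let $I_+$ index the $n$ roots in the right half-plane. By the symmetry of the roots,
\[
\lambda_{I_+}=\lambda_+:=\sum_{j=1}^{2n}|\operatorname{Re}\alpha_j|,\qquad
\operatorname{Re}\lambda_I=2\sum_{j\in I}\operatorname{Re}\alpha_j\leq\lambda_+-4\gamma\quad\text{for }I\neq I_+.
\]
Since $\chi$ is real and monic, it is negative on $(\lambda_+-4\gamma,\lambda_+)$ and positive on $(\lambda_+,\infty)$.

The function $\lambda_+$ is continuous on $\Tbb^k$, and $\lambda_+(\bar z)=\lambda_+(z)$. Choose a constant $\delta>0$ such that $\rho:=\delta\sqrt p<2\gamma$ on $\Tbb^k$, and then a Hermitian $c\in\Ac_k$ with $|c-\lambda_+|<\rho$. It follows that
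\[
\lambda_+-4\gamma<c-\rho<\lambda_+<c+\rho,\qquad\text{so}\qquad \chi(c+\rho)\chi(c-\rho)<0\quad\text{on }\Tbb^k.
\]
Expanding in powers of $\rho$ and using $\rho^2=\delta^2p$, we can write $\chi(c\pm\rho)=A\pm B\rho$ with Hermitian $A,B\in\Bc_k$. Hence
\[
s:=-\chi(c+\rho)\chi(c-\rho)=\delta^2pB^2-A^2
\]
is a positive element of $\Bc_k$. In particular $B$ has no zero, and $a_n:=A/(\delta B)$, $b_n:=1/(\delta B)$ satisfy $p=|a_n|^2+s|b_n|^2$. Finally,
\[
y_0:=Y(c+\rho,\xi)\,Y(c-\rho,\xi)
\]
is even in $\rho$, so it belongs to $\Bc_k[\xi]$. Lemma~\ref{lem:norm} gives $y_0y_0^*\equiv-s\pmod f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Consider the $\Bc_k$-linear map
\[
(u,v)\longmapsto u-y_0v\bmod f
\]
on pairs of polynomials in $\xi$ of degree less than $n$. Its domain and its target $\Bc_k[\xi]/(f)$ are both free of rank $2n$. Since $f^*=f$, the relation $u\equiv y_0v$ implies
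\begin{equation}\label{eq:cong}
uu^*+s\,vv^*\equiv(y_0y_0^*+s)\,vv^*\equiv0\pmod f.
\end{equation}
Evaluate the coefficients at a point of $\Tbb^k$, and suppose that a pair $(u,v)$ of complex polynomials lies in the kernel there. The left side of \eqref{eq:cong} has degree less than $2n$, so it vanishes. On the imaginary axis it equals $|u|^2+s|v|^2$, and hence $u=v=0$. Therefore the determinant of the map has no zero on $\Tbb^k$, and the map is invertible over $\Bc_k$.

Consequently there are $u,v\in\Bc_k[\xi]$ of degree at most $n$, with coefficients of $\xi^n$ equal to $a_n$ and $b_n$, such that $u\equiv y_0v$. By \eqref{eq:cong} and a comparison of the coefficients of $\xi^{2n}$,
\[
uu^*+s\,vv^*=(-1)^np\,f=(1-\xi^2)^nP.
\]
Since $1/(1+\xi)=(1-w)/2$ and $\xi/(1+\xi)=(1+w)/2$, the functions $a:=u/(1+\xi)^n$ and $b:=v/(1+\xi)^n$ belong to $D$. As $|1+\xi|^2=1-\xi^2$, they satisfy the first relation in \eqref{eq:step}.

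For the second one, note that $P\equiv p$ modulo $1-w$ and that $p$ is a unit. Thus $1-w$ is invertible in $D/PD$, and $\xi$ defines an element of this ring. By \eqref{eq:f} this element is a root of $f$. Any $y\in D$ representing $y_0(\xi)$ then satisfies $|y|^2+s\in PD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We can write $\Phi=P/q^2$ with positive $P,q\in\Ac_d$, so it suffices to treat $P$. For $d=1$ this is the Fej\'er--Riesz theorem. For $d\geq2$, Proposition~\ref{prop:step} with $w=z_d$ gives $P=|a|^2+s|b|^2$. By induction $s=|c|^2$ with $c\in\Bc_{d-1}^{d-1}$. The vector $(a,bc)\in\Bc_d^d$ is the required factor.
\end{proof}

The same argument shows that the factor can be taken polynomial in one of the variables.

\begin{corollary}\label{cor:D}
If $d\geq2$ and $0\leq k\leq d-1$, then every positive element of $\Bc_k$ is $|c|^2$ for some $c\in\Bc_k^{d-1}$, and every positive element of $D$ is $|u|^2$ for some $u\in D^d$.
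\end{corollary}

\section{Removing the denominators}\label{sec:denom}

Assume $d\geq2$. We make the factor polynomial in one variable after another. The point is that the number of inputs stays equal to $N$ during the whole process.

\begin{proposition}\label{prop:descent}
Let $0\leq k\leq d-1$, let $D=\Bc_k[w,w^{-1}]$, and let $R$ be the ring of Laurent polynomials over $D$ in $d-1-k$ further variables. Let $h\in D$ be positive and $P\in R$. If $P=|x|^2$ for a unimodular vector $x\in R[1/h]^N$, then $P=|u|^2$ for a unimodular vector $u\in R^N$.
\end{proposition}

We may suppose that $h$ is not a unit. Let $\hat D$ and $\hat R$ be the $h$-adic completions of $D$ and $R$, and put $S:=\hat R[1/h]$. These rings inherit the involution. We give $S$ the ring topology in which the sets $h^\ell\hat R$ form a basis of neighborhoods of zero. Then $R[1/h]$ is dense in $S$. Since $h$ is not a zero divisor in $\hat R$ and $\hat R/h^\ell\hat R=R/h^\ell R$, an element of $R[1/h]$ which lies in $h^\ell\hat R$ belongs to $h^\ell R$, for every $\ell\geq0$. The same holds for $D$.

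The ring $R$ is a localization of $\Ac_d$, so $\hat R$ is Noetherian of Krull dimension at most $d$. Every maximal ideal of $\hat R$ contains $h$. Hence $S$ is Noetherian and, by \eqref{eq:MN},
\begin{equation}\label{eq:dim}
\dim S\leq d-1\leq M-2.
\end{equation}

A square matrix $U$ is called unitary if $U^*U=I$. Let $\Gc$ be the closure, in the group of unitary $N\times N$ matrices over $S$, of the subgroup of unitary matrices over $R[1/h]$. We shall find an element of the group $\Gc$ which removes the poles of $x$. Three lemmas are needed. The first one says that the form $|x|^2$, which is definite on the torus, becomes split in the completion.

\begin{lemma}\label{lem:hyp}
The module $\hat D^M$ has a basis $e_1,\dots,e_{M/2},f_1,\dots,f_{M/2}$ which is hyperbolic, that is, $e_i^*e_j=f_i^*f_j=0$ and $e_i^*f_j=\delta_{ij}$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:step}, applied to $h$, gives a positive $s\in\Bc_k$ and $y\in D$ such that $|y|^2=-s(1+h\kappa)$ with a Hermitian $\kappa\in D$. The binomial series for $(1+h\kappa)^{-1/2}$ converges in $\hat D$. Multiplying $y$ by it, we obtain $c_0\in\hat D$ with $|c_0|^2=-s$.

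Choose a Hermitian $g\in\Ac_k$ such that $0<s-g^2<g^2/M$ on $\Tbb^k$. Since $d-1\leq M-2$, Corollary~\ref{cor:D} gives $s-g^2=|c'|^2$ with $c'\in\Bc_k^{M-2}$. Multiply the vector $(g,c')$ by a constant orthogonal matrix whose first column has all entries equal to $1/\sqrt{M-1}$. Each entry of the resulting vector $(c_1,\dots,c_{M-1})$ differs from $g/\sqrt{M-1}$ by less than $|g|/\sqrt M$, so it has no zero on the torus. We now have
\[
|c_0|^2+|c_1|^2+\dots+|c_{M-1}|^2=0,
\]
and every nonempty proper subsum is a unit of $\hat D$. Indeed, a subsum without $c_0$ is a positive element of $\Bc_k$, and a subsum with $c_0$ is the opposite of the complementary one.

We now use Pfister's doubling. Suppose that square matrices of the same size satisfy $J_1^*J_1=s_1I$ and $J_2^*J_2=s_2I$ with units $s_1,s_2$. Then $J_i^{-1}=J_i^*/s_i$, and direct multiplication shows that
\[
J=\begin{bmatrix}J_1&-J_2^*\\ J_2&J_2J_1^*J_2^{-1}\end{bmatrix}\qquad\text{satisfies}\qquad J^*J=(s_1+s_2)I.
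\]
Starting from the scalars $c_j$ and doubling within each half of the list, we get matrices $J_1,J_2$ of size $M/2$ with $J_1^*J_1=\sigma I$ and $J_2^*J_2=-\sigma I$ for a Hermitian unit $\sigma$. Take as $e_j$ and $f_j$ the columns of
\[
\begin{bmatrix}J_1\\J_2\end{bmatrix}\qquad\text{and}\qquad\frac1{2\sigma}\begin{bmatrix}J_1\\-J_2\end{bmatrix},
\]
respectively. They satisfy the stated relations, and they form a basis because their Gram matrix is invertible.
\end{proof}

\begin{lemma}\label{lem:refl}
Let $v\in\hat D[1/h]^N$ satisfy $|v|^2=1$ and have at least $d$ zero entries. Then $I-2vv^*\in\Gc$.
\end{lemma}

\begin{proof}
Fix $m\geq0$ with $v\in h^{-m}\hat D^N$, and let $\ell\geq1$. Choose $v'\in h^{-m}D^N$ such that $v'-v\in h^{2\ell+m}\hat D^N$ and $v'$ vanishes wherever $v$ has a zero entry. Since $h$ has no zero on the torus, the nonzero entries of $h^{-2\ell-m}v'$ can be approximated uniformly by Laurent polynomials. Subtracting $h^{2\ell+m}$ times such approximations, we keep the previous properties and obtain in addition $|v'|^2<1$ on the torus.

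The element $1-|v'|^2=|v|^2-|v'|^2$ of $D[1/h]$ lies in $h^{2\ell}\hat D$. So it equals $h^{2\ell}\tau$ with $\tau\in D$, and $\tau$ is positive. By Corollary~\ref{cor:D}, $\tau=|u|^2$ with $u\in D^d$. Place the entries of $h^\ell u$ in $d$ positions where $v$ is zero. This turns $v'$ into a vector $v_\ell\in D[1/h]^N$ with $|v_\ell|^2=1$ and $v_\ell-v\in h^\ell\hat D^N$. The matrices $I-2v_\ell v_\ell^*$ are unitary over $R[1/h]$ and converge to $I-2vv^*$.
\end{proof}

The $d$ spare positions in Lemma~\ref{lem:refl} may change from one reflection to the next. This is why no new inputs will be consumed.

For $e,v\in S^N$ with $|e|^2=e^*v=0$, and for $\tau\in S$ with $\tau^*=-\tau$, define the Eichler transformation and the transvection
\[
E(e,v):=I+ve^*-ev^*-\tfrac12|v|^2ee^*,\qquad T(e,\tau):=I+\tau ee^*.
\]
Both are unitary, $T(e,\tau)$ is additive in $\tau$ and commutes with $E(e,v)$, and
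\begin{align}
E(e,v)E(e,v')&=E(e,v+v')\,T\big(e,\tfrac12(v'^*v-v^*v')\big),\label{eq:add}\\
UE(e,v)U^{-1}&=E(Ue,Uv)\qquad\text{for every unitary }U.\label{eq:conj}
\end{align}
Divide the $N=2M$ coordinates into two blocks of size $M$. Applying Lemma~\ref{lem:hyp} to each block, we obtain a hyperbolic basis $e_1,\dots,e_M,f_1,\dots,f_M$ of $\hat D^N$ in which every pair $e_j,f_j$ is supported in one block. The \emph{elementary matrices} of this basis are
\begin{equation}\label{eq:elem}
T(e,\tau),\quad E(e,\lambda e'),\qquad e\in\{e_i,f_i\},\quad e'\in\{e_j,f_j\},\quad i\neq j,\quad \lambda\in S,\quad \tau=-\tau^*\in S.
\end{equation}

\begin{lemma}\label{lem:elem}
All the matrices \eqref{eq:elem} belong to $\Gc$.
\end{lemma}

\begin{proof}
Let $e$ be a vector of the hyperbolic basis, and let $\epsilon$ be a canonical basis vector in the block which does not support $e$. For $\mu\in D[1/h]$, the vector $v=\epsilon+\frac12\mu^*e$ satisfies $|v|^2=1$. It has at least $N-M-1\geq d$ zero entries, and
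\[
(I-2\epsilon\epsilon^*)(I-2vv^*)=E(e,\mu\epsilon).
\]
Hence $E(e,\mu\epsilon)\in\Gc$ by Lemma~\ref{lem:refl}. Let $\zeta$ be a monomial in the further variables of $R$. The diagonal matrix which multiplies $\epsilon$ by $\zeta$ and fixes the other canonical vectors is unitary over $R$ and fixes $e$. By \eqref{eq:conj} we get $E(e,\mu\zeta\epsilon)\in\Gc$.

By \eqref{eq:add}, the commutator of $E(e,\mu\zeta\epsilon)$ and $E(e,\epsilon)$ is $T(e,\mu\zeta-(\mu\zeta)^*)$. Finite sums of elements $\mu\zeta$ are dense in $S$, and every $\tau=-\tau^*$ equals $\frac12\tau-(\frac12\tau)^*$. Therefore all the $T(e,\tau)$ are in $\Gc$. Using \eqref{eq:add} and density once more, we find that $E(e,v)\in\Gc$ for every $v\in S^N$ supported in the block which does not support $e$.

It remains to treat $E(e,\lambda e')$ when $e$ and $e'$ are supported in the same block. Take a pair $e_l,f_l$ in the other block, and put $U:=E(e',-\lambda^*e_l)\in\Gc$. Then $Ue=e$ and $Uf_l=f_l+\lambda e'$. By \eqref{eq:conj} and \eqref{eq:add},
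\[
UE(e,f_l)U^{-1}=E(e,f_l+\lambda e')=E(e,f_l)E(e,\lambda e').
\]
Since $E(e,f_l)\in\Gc$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
The vector $x$ is unimodular over $S$. In view of \eqref{eq:dim}, Lemma~\ref{lem:trans} in the appendix gives a product of elementary matrices which maps $x$ to
\[
x_0:=e_1+\tfrac12Pf_1\in\hat R^N.
\]
This product lies in $\Gc$ by Lemma~\ref{lem:elem}. Hence there is a unitary matrix $U$ over $R[1/h]$ such that $u:=Ux\in x_0+h\hat R^N$. The entries of $u$ lie both in $R[1/h]$ and in $\hat R$, so $u\in R^N$. Moreover $|u|^2=|x|^2=P$.

The ideal of $R$ generated by the entries of $u$ contains a power of $h$, because $u$ is unimodular over $R[1/h]$. It also contains an element congruent to $1$ modulo $h$, because $f_1^*u\equiv f_1^*x_0=1$ in $\hat R/h\hat R=R/hR$. So it is the unit ideal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
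The case $d=1$ is the Fej\'er--Riesz theorem, so let $d\geq2$. For $0\leq j\leq d$, let $R_j$ be the ring of Laurent polynomials in $z_1,\dots,z_j$ whose coefficients are stable rational functions of $z_{j+1},\dots,z_d$. Thus $R_0=\Bc_d$ and $R_d=\Ac_d$. We show by induction on $j$ that $P=|x|^2$ for a unimodular $x\in R_j^N$.

For $j=0$, take the factor given by part (i) and pad it with zeros. It is unimodular because $x^*x=P$ is a unit of $\Bc_d$. Suppose that the claim holds for some $j<d$. The entries of $x$, and the coefficients of a linear combination of them equal to $1$, have a common denominator $h$ which is a positive Laurent polynomial in $z_{j+1},\dots,z_d$. So $x$ is a unimodular vector over $R_{j+1}[1/h]$. Proposition~\ref{prop:descent}, with $w=z_{j+1}$, $k=d-j-1$, and $R=R_{j+1}$, gives the claim for $j+1$. The case $j=d$ is the assertion.
\end{proof}

\section{The lower bound}\label{sec:lower}

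\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Each term $\varepsilon/d+1-\cos\theta_j$ is a squared modulus by the Fej\'er--Riesz theorem. So $d$ inputs suffice for \eqref{eq:nn}.

Conversely, let $P_\varepsilon=b^*b$ with $b\in\Ac_d^r$. This is an identity of Laurent polynomials, so we may evaluate it at $z=e^\eta:=(e^{\eta_1},\dots,e^{\eta_d})$ with $\eta\in\Rbb^d$. Define the maps $u,v:\Rbb^d\to\Rbb^r$ by
\[
u(\eta)=\tfrac12\big(b(e^\eta)+b(e^{-\eta})\big),\qquad v(\eta)=\tfrac12\big(b(e^\eta)-b(e^{-\eta})\big).
\]
With the Euclidean norm we obtain
\[
F(\eta):=\varepsilon-\sum_{j=1}^d(\cosh\eta_j-1)=\|u(\eta)\|^2-\|v(\eta)\|^2.
\]
The set $\Sigma=\{F=0\}$ is the boundary of a symmetric convex body, and $\nabla F\neq0$ on $\Sigma$. If $v$ vanished at a point of $\Sigma$, then so would $u$, and the last display would give $\nabla F=0$ there. Hence $v$ is an odd map from $\Sigma$ to $\Rbb^r\setminus\{0\}$. Radial projection identifies $\Sigma$ with the unit sphere of $\Rbb^d$ and respects antipodes. The Borsuk--Ulam theorem yields $r\geq d$.
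\end{proof}

\section{Shaping filters for spectral estimators}\label{sec:filters}

We return to the identification problem of Section~\ref{sec:classic}.

\begin{corollary}\label{cor:estimator}
Let $\hat\Phi=(\hat P/\hat Q)^\nu$ be as in \eqref{eq:estimator}, with any integer $\nu\geq1$.
\begin{enumerate}
\item[(a)] There are causal FIR filters $a,b\in\Ac_d^{N}$ such that $\hat P=|b|^2$ and $\hat Q=|a|^2$.
\item[(b)] There is $W\in\Bc_d^d$ such that $\sum_{j=1}^dW_j\nb_j$ has spectral density $\hat\Phi$.
\item[(c)] With $\kappa=\lceil\nu/2\rceil$, there are causal FIR filters $c_1,\dots,c_N$ such that the stationary solution of
\[
\hat Q^{\kappa}\,\yb=c_1\nb_1+\dots+c_N\nb_N
\]
has spectral density $\hat\Phi$.
\end{enumerate}
The fields in (b) and (c) have exactly the covariances matched by $\hat\Phi$.
\end{corollary}

\begin{proof}
Parts (a) and (b) are Theorem~\ref{thm:main}(ii) and (i). For (c), apply Theorem~\ref{thm:main}(ii) to $\hat P^\nu\hat Q^{2\kappa-\nu}$.
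\end{proof}

For even $\nu$, parts (b) and (c) also follow from the obvious two-sided filter $(\hat P/\hat Q)^{\nu/2}$. No such shortcut is available for (a), nor for odd $\nu$, which includes the classic estimator with $\nu=1$.

Part (ii) of the theorem has a direct probabilistic meaning. If a stationary field has finitely many nonzero covariances and a positive spectral density, then a causal moving average of at most $4d$ white noises has the same covariances, whatever the range of dependence. We finish with vector-valued fields, which arise in \cite{ZFKZ}.

\begin{corollary}\label{cor:matrix}
Let $P=P^*\in\Ac_d^{m\times m}$ be positive definite on $\Tbb^d$. Then $P=B^*B$ for a matrix $B$ over $\Ac_d$ with at most $m(4d+1)-1$ rows.
\end{corollary}

\begin{proof}
We use induction on $m$, the case $m=1$ being Theorem~\ref{thm:main}(ii). Write
\[
P=\begin{bmatrix}p&a^*\\a&C\end{bmatrix},\qquad C_0:=C-aa^*/p,
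\]
so that $p$ and $C_0$ are positive definite on the torus. Fix a constant $\delta>0$ with $\delta^2<\min p$. For $\ell\in\Ac_d^{m-1}$ put $e:=a-p\ell$. Then
\[
\begin{bmatrix}1&0\\-\ell&I\end{bmatrix}P\begin{bmatrix}1&-\ell^*\\0&I\end{bmatrix}
=\begin{bmatrix}\delta\\e/\delta\end{bmatrix}\begin{bmatrix}\delta\\e/\delta\end{bmatrix}^*
+\begin{bmatrix}p-\delta^2&0\\0&C_0+(p^{-1}-\delta^{-2})ee^*\end{bmatrix}.
\]
The last block has entries in $\Ac_d$, since so do all the other terms. It is positive definite if $\ell$ is uniformly close to $a/p$. The triangular factors are invertible over $\Ac_d$. Hence passing from $m-1$ to $m$ costs at most $1+4d$ rows.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that spectral factorization on $\Zbb^d$ is always possible for a positive rational density, with a number of white noise inputs which is linear in $d$ and independent of the density. Stable rational filters need at most $d$ inputs, and the worst case for FIR factors of a trigonometric polynomial lies between $d$ and $4d$. Combined with the estimator of \cite{ZZ}, this leads from feasible moment data to a shaping filter in every dimension.

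Some questions are left open. We do not determine the exact value of $r(d)$, and our lower bound concerns polynomial factors only. We give no degree bounds: the construction uses polynomial approximation and a product over $\binom{2n}{n}$ subsets, so it is not a practical algorithm in its present form. Finally, the filters are causal in the FIR case, but no causality is claimed for their denominators in the rational case.

\appendix
\section{Transitivity of the elementary matrices}

The following is a standard consequence of stable range conditions; compare \cite{Bass,MKV}. We include a proof of the form used in Section~\ref{sec:denom}.

\begin{lemma}\label{lem:trans}
Let $S$ be a commutative Noetherian $\mathbb Q$-algebra with an involution and with $\dim S\leq M-2$. Let $e_1,\dots,e_M,f_1,\dots,f_M$ be a hyperbolic basis of $S^{2M}$. Then every unimodular $x\in S^{2M}$ is mapped to $e_1+\frac12|x|^2f_1$ by a product of matrices \eqref{eq:elem}.
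\end{lemma}

\begin{proof}
We first recall a fact going back to Kronecker. For any $p_1,\dots,p_M\in S$ there are integers $n_j$ such that the elements $p_j':=p_j+n_jp_M$, $j<M$, generate an ideal with the same radical as $(p_1,\dots,p_M)$. To see this, choose $n_j$ successively so that $p'_j$ avoids those minimal primes of $(p'_1,\dots,p'_{j-1})$ which do not contain $p_M$. There are finitely many such primes, and each excludes at most one integer. By induction, a prime containing $p'_1,\dots,p'_j$ but not $p_M$ has height at least $j$. For $j=M-1$ there is no such prime, which proves the fact.

It follows that elementary row operations bring any unimodular vector of length $M$ to any canonical basis vector. Indeed, one first makes the first $M-1$ entries unimodular, and then makes the last one equal to $1$. The same is true over every quotient of $S$.

Now write $x=\sum_j(p_je_j+q_jf_j)$. For $i\neq j$, the matrix $E(f_j,\lambda e_i)$ acts by
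\begin{equation}\label{eq:op}
p_i\mapsto p_i+\lambda p_j,\qquad q_j\mapsto q_j-\lambda^*q_i.
\end{equation}
So we can perform any elementary row operation on $p$ or on $q$, at the price of a corresponding one on the other vector. These operations preserve the ideal $\mathfrak a:=(p_1,\dots,p_M)$.

Since $q$ is unimodular modulo $\mathfrak a$, we can first arrange that $q\equiv(0,\dots,0,1)$ modulo $\mathfrak a$. Next we replace $p_j$ by $p'_j$ for $j<M$ by means of \eqref{eq:op}. This changes $q_M$ by multiples of $q_1,\dots,q_{M-1}\in\mathfrak a$, so $q_M\equiv1$ still holds. Now $(p_1,\dots,p_{M-1})$ has the same radical as $\mathfrak a$, and hence $(p_1,\dots,p_{M-1},q_M)$ is unimodular. Exchange the names of $e_M$ and $f_M$, which does not alter the family \eqref{eq:elem}. The vector $p$ is then unimodular, and by \eqref{eq:op} we can reach $p=(1,0,\dots,0)$.

At this point $E(f_1,-q_jf_j)$ sets $q_j$ to zero for $j\geq2$ and leaves the other coordinates unchanged. Finally, $T(f_1,\frac12(q_1^*-q_1))$ replaces $q_1$ by $\frac12(q_1+q_1^*)=\frac12|x|^2$.
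\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Bass} H.~Bass, \emph{$K$-theory and stable algebra}, Publ. Math. Inst. Hautes \'Etudes Sci., 22 (1964).

\bibitem{Benoist} O.~Benoist, \emph{On Hilbert's 17th problem in low degree}, Algebra Number Theory, 11 (2017).

\bibitem{BEL} C.~I. Byrnes, P.~Enqvist, and A.~Lindquist, \emph{Cepstral coefficients, covariance lags, and pole-zero models for finite data strings}, IEEE Trans. Signal Process., 49 (2001).

\bibitem{BGL} C.~I. Byrnes, S.~V. Gusev, and A.~Lindquist, \emph{A convex optimization approach to the rational covariance extension problem}, SIAM J. Control Optim., 37 (1998).

\bibitem{Cassels} J.~W.~S. Cassels, \emph{On the representation of rational functions as sums of squares}, Acta Arith., 9 (1964).

\bibitem{CPSS} M.~Charina, M.~Putinar, C.~Scheiderer, and J.~St\"ockler, \emph{A real algebra perspective on multivariate tight wavelet frames}, arXiv:1202.3596.

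\bibitem{CDLR} M.~D. Choi, Z.~D. Dai, T.~Y. Lam, and B.~Reznick, \emph{The Pythagoras number of some affine algebras and local algebras}, J. Reine Angew. Math., 336 (1982).

\bibitem{DLP} Z.~D. Dai, T.~Y. Lam, and C.~K. Peng, \emph{Levels in algebra and topology}, Bull. Amer. Math. Soc., 3 (1980).

\bibitem{Dritschel04} M.~A. Dritschel, \emph{On factorization of trigonometric polynomials}, Integral Equations Operator Theory, 49 (2004).

\bibitem{Dritschel} M.~A. Dritschel, \emph{Factoring non-negative operator valued trigonometric polynomials in two variables}, arXiv:1811.06005.

\bibitem{DKMV} M.~A. Dritschel, I.~Klep, S.~McCullough, and J.~Vol\v{c}i\v{c}, \emph{Addendum to ``Factoring non-negative operator valued trigonometric polynomials in two variables''}, arXiv:2608.23073.

\bibitem{Enqvist} P.~Enqvist, \emph{A convex optimization approach to ARMA$(n,m)$ model design from covariance and cepstral data}, SIAM J. Control Optim., 43 (2004).

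\bibitem{Georgiou} T.~T. Georgiou, \emph{Realization of power spectra from partial covariance sequences}, IEEE Trans. Acoust. Speech Signal Process., 35 (1987).

\bibitem{GW} J.~S. Geronimo and H.~J. Woerdeman, \emph{Positive extensions, Fej\'er--Riesz factorization and autoregressive filters in two variables}, Ann. of Math., 160 (2004).

\bibitem{Kneser} M.~Kneser, \emph{Strong approximation}, in Algebraic Groups and Discontinuous Subgroups, Proc. Sympos. Pure Math. 9, AMS, 1966.

\bibitem{Lam} T.~Y. Lam, \emph{Introduction to Quadratic Forms over Fields}, AMS, 2005.

\bibitem{MKV} B.~A. Magurn, W.~van der Kallen, and L.~N. Vaserstein, \emph{Absolute stable rank and Witt cancellation for noncommutative rings}, Invent. Math., 91 (1988).

\bibitem{Mahe} L.~Mah\'e, \emph{Level and Pythagoras number of some geometric rings}, Math. Z., 204 (1990); erratum, 209 (1992).

\bibitem{Pfister} A.~Pfister, \emph{Zur Darstellung definiter Funktionen als Summe von Quadraten}, Invent. Math., 4 (1967).

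\bibitem{RKL} A.~Ringh, J.~Karlsson, and A.~Lindquist, \emph{Multidimensional rational covariance extension with applications to spectral estimation and image compression}, SIAM J. Control Optim., 54 (2016).

\bibitem{Scheiderer00} C.~Scheiderer, \emph{Sums of squares of regular functions on real algebraic varieties}, Trans. Amer. Math. Soc., 352 (2000).

\bibitem{Scheiderer06} C.~Scheiderer, \emph{Sums of squares on real algebraic surfaces}, Manuscripta Math., 119 (2006).

\bibitem{Schmudgen} K.~Schm\"udgen, \emph{The $K$-moment problem for compact semi-algebraic sets}, Math. Ann., 289 (1991).

\bibitem{ZFKZ} B.~Zhu, A.~Ferrante, J.~Karlsson, and M.~Zorzi, \emph{M$^2$-spectral estimation: A flexible approach ensuring rational solutions}, arXiv:2004.14778.

\bibitem{ZZ} B.~Zhu and M.~Zorzi, \emph{A well-posed multidimensional rational covariance and generalized cepstral extension problem}, SIAM J. Control Optim., 61 (2023); arXiv:2110.06425.

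\bibitem{ZZ2} B.~Zhu and M.~Zorzi, \emph{On the statistical consistency of a generalized cepstral estimator}, arXiv:2301.06784.

\end{thebibliography}

\end{document}
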